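\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Kos}{\mathcal K^n_{os}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\begin{center}
{\large\bf The sharp Gaussian Brunn-Minkowski inequality\\ for symmetric convex bodies in high dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
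\vskip 12pt
\begin{center}
\begin{minipage}{14cm}
{\bf Abstract:} Let $R(K)$ be the radius of the centered ball having the same Gaussian measure as $K\subset\R^n$. For every $a_0>0$ and all large $n$, it is proved that
$$R(\lambda K+(1-\lambda)L)\ge\lambda R(K)+(1-\lambda)R(L)$$
for all origin-symmetric convex bodies $K,L$ with measures in $[a_0,1-e^{-c_0n^{1/3}}]$, with equality only for balls or $K=L$. This confirms Livshyts's symmetric Ehrhard conjecture at every fixed measure in high dimensions, and determines the largest Brunn-Minkowski exponent for symmetric bodies of measure at least $a$. The order $n^{1/3}$ is optimal.
\end{minipage}
\end{center}

\section{\bf Introduction}

We work in $\R^n$ with the standard Gaussian measure $\gamma$. Let $\varphi$ and $\Phi$ be the density and the distribution function of a standard Gaussian variable, and let $\Kos$ be the class of origin-symmetric convex bodies. The measure $\gamma$ has \emph{Brunn-Minkowski exponent} $\alpha$ on a class of bodies if
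\begin{equation}\label{BM}
\gamma(\lambda K+(1-\lambda)L)^\alpha\ge\lambda\gamma(K)^\alpha+(1-\lambda)\gamma(L)^\alpha
\end{equation}
for all $K,L$ in the class and all $\lambda\in[0,1]$.

In 2010, Gardner and Zvavitch \cite{GZ} raised the question of whether $\alpha=\frac1n$ is admissible for convex bodies containing the origin. Nayar and Tkocz \cite{NT} showed that it is not, and Kolesnikov and Livshyts \cite{KL} obtained $\alpha=\frac1{2n}$. In 2026, Xiong and Yang \cite{XY} gave asymptotically matching bounds for the largest exponent, also for generalized Gaussian distributions. Yang \cite{Yang} then found its exact value for $\gamma$. On $\Kos$ the largest exponent is $\frac1n$, by Eskenazis and Moschidis \cite{EM}. This was extended to rotationally invariant log-concave measures in \cite{CR}. For all even log-concave measures it follows, by \cite{LMNZ}, from the log-Brunn-Minkowski inequality, a proof of which was recently announced in \cite{OAI}.

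These exponents are dictated by bodies of \emph{very small} measure. At a fixed measure, far more is given by Ehrhard's inequality \cite{Ehr,Bor}, which says that
\begin{equation}\label{F}
F(\gamma(\lambda K+(1-\lambda)L))\ge\lambda F(\gamma(K))+(1-\lambda)F(\gamma(L))
\end{equation}
holds with $F=\Phi^{-1}$. However, Ehrhard's inequality is modeled on half-spaces, and it is strict for distinct symmetric bodies \cite{SvH}. What is the optimal $F$ on $\Kos$?

Livshyts \cite{Liv} conjectured the answer. Let $F_k(a)$ be the radius of the round cylinder $rB^k\times\R^{n-k}$ of measure $a$. An increasing function $F$ satisfying \eqref{F} must obey $F''/F'\le\min_kF_k''/F_k'$. Her \emph{symmetric Ehrhard conjecture} asserts that \eqref{F} holds on $\Kos$ when $F''/F'=\min_kF_k''/F_k'$. She proved \eqref{F} with a non-optimal $F$, and a lower bound for the local exponent which is attained exactly by cylinders. We know of no published proof of the conjecture on any interval of measures when $n\ge2$.

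Write $R(K)=F_n(\gamma(K))$ for the \emph{Gaussian radius} of $K$. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. If $a_0\in(0,1)$, $n\ge n_0(a_0)$, and $K,L\in\Kos$ have measures in $[a_0,1-e^{-c_0n^{1/3}}]$, then for all $\lambda\in(0,1)$,
\begin{equation}\label{sharp}
R(\lambda K+(1-\lambda)L)\ge\lambda R(K)+(1-\lambda)R(L).
\end{equation}
Equality holds if and only if $K=L$ or both bodies are centered balls.
\end{theorem}

Applied to truncated cylinders, Theorem \ref{main} shows that the minimum in the conjecture is attained at $k=n$ on this interval. So \eqref{sharp} is precisely the conjectured inequality there. The order $n^{1/3}$ cannot be improved: the theorem is false for $c_0>(3\log2)^{2/3}$, by Proposition \ref{strip}.

The same proof solves the exponent problem at a prescribed measure. Let $J_\circ(s)$, proportional to $s^{n-1}e^{-s^2/2}$, be the density of $|x|$ under $\gamma$.

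\begin{theorem}\label{exponent}
Let $n\ge n_0(a_0)$, $a\in[a_0,1-e^{-c_0n^{1/3}}]$ and $R=F_n(a)$. The largest $\alpha$ such that \eqref{BM} holds for all $K,L\in\Kos$ of measure at least $a$ is
$$\alpha(n,a)=1+\frac{a\,(R^2-n+1)}{R\,J_\circ(R)}.$$
\end{theorem}

Our approach differs from the $L^2$ method of \cite{KL,EM,Liv,XY,Yang}. It is a form of localization \cite{LS}, based on $L^1$ transport as in Klartag \cite{Kla}. The new point is that the potential transporting a convex body to its complement is \emph{convex} (Lemma \ref{dec}). Space then splits into infinite rays, each of which gives the same mass to the body. Symmetry forces the rays to be narrow on average (Lemma \ref{sym}). A narrow ray is skewed, and the skewness is the gain over Ehrhard's inequality (Lemma \ref{avg}). Above measure $\frac12$ this suffices. Near and below $\frac12$ we also let the rays move.

Several ingredients are adapted from earlier work. Lemma \ref{conc} uses Borell's maximum principle \cite{Bor}, and the relevance of a convex logarithmic derivative appears in Ivanisvili \cite{Iva}. The use of barycentric transport to produce convex potentials comes from \cite{GRST,GJ}. Lemma \ref{sym} refines the even Poincar\'e inequality of \cite{CFM} by a radial-spherical splitting, as in \cite{CR}. The moving rays form a generalized geodesic in the sense of \cite{AGS}.

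Section 2 contains the one-dimensional tools. Theorems \ref{main} and \ref{exponent} are proved in Section 3. Section 4 gives the asymptotics of the exponent and the sharpness of the range, and Section 5 describes what remains open.

\section{\bf Preliminaries}

Put $m=n-1$ and
$$M(z)=\frac{\Phi(z)}{\varphi(z)}=\int_0^\infty e^{zt-t^2/2}dt.$$
Then $M$ is log-convex and $M'=1+zM$. The letters $a$ and $z$ are always related by $a=\Phi(z)$.

A \emph{needle} is a probability density $J(s)=P(s)e^{-s^2/2}$ on a half-line $(s_0,\infty)$, where $s_0\in\R$ and $P$ is a polynomial of degree at most $m$ whose roots are real and at most $s_0$. Let $G$ be its distribution function, $b=J'/J$, $\sigma=G^{-1}(a)$ and $\tau=s-\sigma$. Then
$$P(s)=P(\sigma)\prod_{i=1}^m(1+\alpha_i\tau)\quad\text{with }\alpha_i\ge0.$$
Define $k=k(J)$ and $p=p(J)$ by
\begin{equation}\label{kp}
-\frac{J'(\sigma)}{J(\sigma)^2}=\frac{z+k}{\varphi(z)},\qquad p=1-\frac{aJ'(\sigma)}{J(\sigma)^2}=1+M(z)(z+k).
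\end{equation}
Write $k_\circ,p_\circ$ for the values at $J_\circ$. Note that $p_\circ$ is the number displayed in Theorem \ref{exponent}.

\begin{lemma}\label{conc}
Let $J_0,\dots,J_N$ be needles, $\Psi_i=\Phi^{-1}\circ G_i$, and let $\lambda_1,\dots,\lambda_N>0$ have sum $1$. Suppose that whenever $s_i$ lies in the half-line of $J_i$ for $1\le i\le N$, the point $\bar s=\sum\lambda_is_i$ lies in that of $J_0$ and $b_0(\bar s)\le\sum\lambda_ib_i(s_i)$. Then $\Psi_0(\bar s)\ge\sum\lambda_i\Psi_i(s_i)$.
\end{lemma}

\begin{proof}
Put $\bar\Psi=\sum\lambda_i\Psi_i(s_i)$. If the claim fails, then $\Phi(\bar\Psi-\delta)-G_0(\bar s)$ is positive somewhere for some $\delta>0$. Its upper limit is nonpositive if some $s_i\to\infty$, or if all $s_i$ stay bounded and one tends to its left endpoint. So it has an interior maximum.

There $\varphi(\bar\Psi-\delta)\Psi_i'(s_i)=J_0(\bar s)$, so all $\Psi_i'(s_i)$ equal one number $v>0$. Since $\Psi_i''=\Psi_i'(b_i+\Psi_i\Psi_i')$, the second derivative in the direction $(1,\dots,1)$ equals
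$$J_0(\bar s)\Big(\sum\lambda_ib_i(s_i)-b_0(\bar s)+\delta v\Big)>0,$$
a contradiction.
\end{proof}

The function $b$ of a needle is convex. Hence $\Phi^{-1}\circ G$ is concave, which means that $k(J)\ge0$.

We use the following duality \cite[Theorem 2.11]{GRST}. The minimum is attained by \cite{BBP}, and the maximum by the Arzel\`a-Ascoli theorem.

\begin{theorem}\label{dual}
If $\nu_0,\nu_1$ are probability measures on $\R^n$ with finite first moments, then
$$\max\Big\{\int u\,d(\nu_1-\nu_0):u\text{ convex and $1$-Lipschitz}\Big\}=\min_{X\sim\nu_0,\,Y\sim\nu_1}\E\big|Y-\E[X|Y]\big|.$$
\end{theorem}

Finally, let $f$ be a log-concave density on $\R$ with standard deviation $\varsigma$, and let $\sigma$ be its $a$-quantile. It is standard that, with constants uniform for $a$ in compact subsets of $(0,1)$,
\begin{equation}\label{lc}
f(\sigma)\ge c/\varsigma,\qquad f(\sigma+\tau)\le C\varsigma^{-1}e^{-c|\tau|/\varsigma},\qquad|(\log f)'(\sigma)|\le C/\varsigma.
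\end{equation}

\section{\bf Proof of the main results}

\subsection{Decomposition into balanced rays}

\begin{lemma}\label{dec}
Let $K\in\Kos$ and $a=\gamma(K)$. There are an even convex function $u$ and a partition of $\R^n$, up to a null set, into rays
$$\{y+s\theta:s>s_0\},\qquad|\theta|=1,\quad y\perp\theta,\quad s_0\ge0,$$
on which $\nabla u=\theta$, with the following property. On almost every ray, the conditional density of $\gamma$ is a needle $J$, and $K$ meets the ray in $\{s_0<s\le\sigma\}$, where $\sigma$ is the $a$-quantile of $J$.
\end{lemma}

From now on, $\E$ applied to data of a ray denotes the average over rays with respect to $\gamma$.

\begin{proof}
\step1 Construct the potential.

Apply Theorem \ref{dual} to the normalized restrictions $\nu_0,\nu_1$ of $\gamma$ to $K$ and $K^c$. By averaging, take the maximizer $u$ even. For an optimal coupling put $\bar X=\E[X|Y]\in K$. Both inequalities in
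$$u(Y)-\E[u(X)|Y]\le u(Y)-u(\bar X)\le|Y-\bar X|$$
are almost surely equalities, and $Y\ne\bar X$. The second equality gives $\nabla u(Y)=\theta:=(Y-\bar X)/|Y-\bar X|$, and shows that the tangent plane of $u$ at $Y$ also touches at $\bar X$. The first shows that it touches at $X$. Thus $\nabla u(X)=\theta$ almost surely, and $|\nabla u|=1$ almost everywhere.

\step2 Disintegrate along rays.

If a unit vector $\theta$ is a subgradient at $x$, then $u(x+t\theta)=u(x)+t$ and $\nabla u(x+t\theta)=\theta$ for all $t>0$, because $u$ is convex and $1$-Lipschitz. This defines the maximal rays. Moreover $s=\langle x,\nabla u(x)\rangle\ge u(x)-u(0)\ge0$.

We use the standard disintegration along transport rays \cite{CaFM,Kla}. The initial points form a null set, and off this set $\nabla u$ is countably Lipschitz. For $x$ in a level set of $u$, the map $(x,t)\mapsto x+t\nabla u(x)$ has Jacobian $\prod(1+ta_i)$, where $a_i\ge0$ are the eigenvalues of $\nabla^2u(x)$ on $\theta^\perp$. The eigenvalues at the image point are $a_i/(1+ta_i)$ almost everywhere. Hence almost every conditional density is a needle, and
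\begin{equation}\label{lap}
b(s)=\Delta u(y+s\theta)-s\quad\text{for almost every }s,
\end{equation}
where $\nabla^2u$ is the Alexandrov Hessian. Call such rays \emph{good}.

Let $\sigma'$ be the largest $s$ with $y+s\theta\in K$, and let $a'=G(\sigma')$, with $a'=0$ if there is no such $s$. The point $Y$ lies beyond $\bar X\in K$ on its ray. So almost every point of $K^c$ has $s>\sigma'$. Thus, on almost every ray, $K$ is an initial segment of mass $a'$, and $\E a'=a$.

\step3 Prove that $a'=a$.

Consider good rays $0,\dots,N$ on which $u$ has the same tangent plane $l$, with $y_0=\sum_{i\ge1}\lambda_iy_i$. The set $\{u=l\}$ is convex. For points $x_i$ in it,
$$(u-l)\Big(\sum\lambda_ix_i+h\Big)\le\sum\lambda_i(u-l)(x_i+h).$$
So $\Delta u(\sum\lambda_ix_i)\le\sum\lambda_i\Delta u(x_i)$ whenever these Hessians exist. By \eqref{lap} and continuity, Lemma \ref{conc} applies. If $a_i'>0$ for $i\ge1$, the convexity of $K$ gives $\sigma_0'\ge\sum\lambda_i\sigma_i'$. Hence $\Phi^{-1}(a_0')\ge\sum\lambda_i\Phi^{-1}(a_i')$, and so
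$$\log a_0'\ge\sum\lambda_i\log a_i'.$$

The mean of a random vector lies in the convex hull of any set carrying its law. Apply this to $(y(X),\log a'(X))$ given $Y$. Since $y(Y)=\E[y(X)|Y]$, we obtain $\log a'(Y)\ge\E[\log a'(X)|Y]$. Integrating gives
$$\frac{\E[(1-a')\log a']}{1-a}\ge\frac{\E[a'\log a']}{a},$$
that is, $\E[(a-a')(\log a'-\log a)]\ge0$. The integrand is negative unless $a'=a$.
\end{proof}

\subsection{Averaging over the rays}\label{sec:avg}

For $\varepsilon\in(0,1)$ put $\Xi(J)=\max_r\int e^{-\varepsilon(s-r)^2}J(s)\,ds$ and
$$B(J)=\frac{\Xi(J_\circ)-\Xi(J)}{\varepsilon},\qquad D(J)=\frac1{\sqrt m}\Big(\int sJ_\circ\,ds-\int sJ\,ds\Big).$$
The functional $B$ is a bounded substitute for $\Var J-\Var J_\circ$.

\begin{lemma}\label{sym}
For $n\ge n_1(\varepsilon)$, the rays of Lemma \ref{dec} satisfy
$$\E B\le2\varepsilon\,\E D,\qquad\E|y|^2\le2n\,\E D.$$
Moreover, $\E D>0$ unless $K$ is a centered ball.
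\end{lemma}

\begin{proof}
Write $r=|x|$, so that $u_r=s/r\in[0,1]$ and $\sqrt m\,\E D=\int(r-s)\,d\gamma$. If this vanishes, the rays issue from the origin and carry $J_\circ$, so $K$ is a ball.

The function $1-u_r$ is nonincreasing in $r$. By Chebyshev's integral inequality for the weight $rJ_\circ(r)$,
$$\E|y|^2\le2\int r^2(1-u_r)\,d\gamma\le\frac{2n}{\int r\,d\gamma}\int(r-s)\,d\gamma\le2n\,\E D.$$

Let $r_0$ attain $\Xi(J_\circ)$. Put $w=e^{-\varepsilon(r-r_0)^2}$ and $d\nu=w\,d\gamma/\Xi(J_\circ)$, so that $\int r\,d\nu=r_0$. Let $\bar u=\int u\,d\nu$. As $u-s$ is constant on each ray, Jensen's inequality gives
$$\E\,\Xi(J)\ge\int e^{-\varepsilon(u-\bar u)^2}d\gamma\ge\Xi(J_\circ)\big(1-\varepsilon(\Var_\nu u-\Var_\nu r)\big).$$

Let $f$ be the density of $r$ under $\nu$, and let $S(r)=f(r)^{-1}\int_r^\infty(t-r_0)f(t)\,dt\ge0$ be its Stein kernel. We have $\Var_\nu h(r)\le\int Sh'^2\,d\nu$, with equality for $h(r)=r$. Apply this to the spherical mean of $u$. On each sphere use the spectral gap $2n$ for even functions. This gives
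$$\Var_\nu u\le\int\Big(Su_r^2+\frac{r^2}{2n}(1-u_r^2)\Big)d\nu.$$
Since $1-u_r^2\le2(r-s)/r$, it follows that
$$\E B\le\E D\cdot\sup_{r>0}\frac{2\sqrt m\,w(r)}r\Big(\frac{r^2}{2n}-S(r)\Big)_+.$$
As $n\to\infty$, we have $r_0/\sqrt n\to1$ and $S\to1/(2+2\varepsilon)$ locally uniformly in $r-r_0$. So the expression under the supremum is eventually at most $2\varepsilon$ on any bounded range of $r-r_0$. Elsewhere it is at most $(2+|r-r_0|)w(r)$, which is below $\varepsilon$ when $|r-r_0|$ is large.
\end{proof}

We compare each needle with a one-parameter family. For $\mu\in[0,1)$ put $\rho=\sqrt{1-\mu^2}$. Let $X_\mu$ have density proportional to $e^{-V_\mu}$, where
$$V_\mu(x)=\frac{\rho^2x^2}2+\mu\sqrt m\,x-m\log\Big(1+\frac{\mu x}{\sqrt m}\Big).$$
Let $J_\mu$ be the density of $\mu\sqrt m/\rho+\rho X_\mu$. Then $J_0=\varphi$, and the other $J_\mu$ are exactly the needles proportional to $(s-s_0)_+^me^{-s^2/2}$. The needle $J_\circ$ corresponds to $\mu_\circ=1/\sqrt2$. Write $k_\mu(z)$ and $p_\mu(z)$ for the quantities \eqref{kp} of $J_\mu$. Thus $p_0=M'$.

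Fix $T\ge0$. In the rest of this subsection, constants depend only on $T$, and we assume that
\begin{equation}\label{H}
z\ge-T,\qquad m\text{ is large},\qquad N:=\sqrt m\,(1+|z|)^{-3}\text{ is large}.
\end{equation}

\begin{lemma}\label{model}
For $-T\le z\le m^{1/6}$, the $a$-quantile of $X_\mu$ is $z+O((1+z^2)/\sqrt m)$, and
$$k_\mu(z)=\frac{2\mu^3}{3\sqrt m}+O\Big(\frac{(1+|z|)^3}m\Big).$$
The same error bound holds for the first two $\mu$-derivatives, and $\partial_zk_\mu=O((1+|z|)^4/m)$.
\end{lemma}

\begin{proof}
Put $\zeta=\mu^3/\sqrt m$. Write $\mathcal O_j$ for a function of $(\mu,w)$ which is $O((1+|w|)^j/m)$, and remains so after applying at most two of the operators $\partial_\mu$ and $(1+|w|)^{-1}\partial_w$.

For $|x|\le m^{1/5}$ we have $V_\mu=x^2/2-\zeta x^3/3+O(x^4/m)$. The substitution $x=w+\zeta(w^2+2)/3$ cancels the terms linear in $\zeta$. The law of $X_\mu$ becomes $\varphi(w)e^{E(w)}dw$, with $E=\mathcal O_4$ and $E'=\mathcal O_3$. The remaining mass and its $\mu$-derivatives are $O(e^{-cm^{2/5}})$.

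Let $-T-1\le w\le2m^{1/6}$. The Gaussian tail beyond $w$ has length scale $(1+|w|)^{-1}$, so
$$1-\Phi(z):=\mathbb P(X_\mu>x(w))=e^{E(w)}(1-\Phi(w))(1+\mathcal O_2).$$
Hence $z=w+\mathcal O_3$. From $\varphi(z)z'=\varphi(w)e^{E}$ we then get $z'=1+\mathcal O_2$ and $z''/z'=zz'-w+E'=\mathcal O_3$. By \eqref{kp},
$$k_\mu=\frac{x_{zz}}{x_z}=\frac{x_{ww}}{x_wz'}-\frac{z''}{z'^2}=\frac{2\zeta}3+\mathcal O_3.$$
Replacing the variable $w$ by $z=w+\mathcal O_3$ preserves these bounds.
\end{proof}

Given a needle $J$, put
$$\beta=\Big(\frac1m\sum\alpha_i^2\Big)^{1/2},\quad d=m\beta-\sum\alpha_i\ge0,\quad\varpi=\sum\alpha_i^3-m\beta^3=\sum(\alpha_i-\beta)^2\Big(\alpha_i+\frac\beta2\Big).$$
By the Cauchy-Schwarz inequality, $\varpi\ge\beta^2d$. The functions
$$j(\tau)=\frac{J(\sigma+\tau)}{J(\sigma)},\qquad j_*(\tau)=(1+\beta\tau)_+^m\,e^{-(\sigma+d)\tau-\tau^2/2}$$
agree to second order at $0$. There is a unique $\mu=\mu(J)$ such that $j_*$ is proportional to $J_\mu(\sigma+d+\cdot)$.

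Let $I_\pm$ and $I_\pm^*$ be the integrals of $j$ and $j_*$ over $\{\pm\tau>0\}$. Put
$$\ell_-=\log\frac{I_-^*}{I_-},\qquad\ell_+=\log\frac{I_+}{I_+^*},\qquad\ell=\ell_-+\ell_+,\qquad\bar\ell=\min\{\ell,1\}.$$
The point $\tau=0$ is the $\Phi(z_*)$-quantile of $j_*$, where the log-odds of $\Phi(z_*)$ exceed those of $a$ by $\ell$. Let $x_*$ be the same quantile of $X_\mu$. Under $j_*$ we have $\tau=\rho(X_\mu-x_*)$, and $\beta\rho=\mu/(\sqrt m+\mu x_*)$.

\begin{lemma}\label{osc}
\begin{enumerate}
\item[(a)] The ratio $j/j_*$ is nondecreasing. Hence $\ell_\pm\ge0$, the normalized densities are at total variation distance at most $\bar\ell$, and $D(J)\le D(J_\mu)+d/\sqrt m$.
\item[(b)] $k(J)\ge k_\mu(z)+c\,\bar\ell\,(1+|z|)^{-3}$.
\item[(c)] If $\ell\le1$, then $\ell\ge c\min\{1,\varpi\rho^3(1+|z|)^3\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f(v)=v/(1+\tau\sqrt v)^2$, so that $f'(v)=(1+\tau\sqrt v)^{-3}$. Then
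$$(\log(j/j_*))''=mf(\beta^2)-\sum f(\alpha_i^2).$$
The function $f$ is concave for $\tau>0$, and $f(v)-2|\tau|v^{3/2}$ is convex for $\tau<0$. So this second derivative is nonnegative for $\tau>0$, and at most $-2|\tau|\varpi$ for $\tau<0$. Thus $j/j_*$ is nondecreasing, and
\begin{equation}\label{cubic}
j(\tau)\le j_*(\tau)e^{-\varpi|\tau|^3/3},\qquad\tau<0.
\end{equation}
The minimum of the normalized densities has integral at least $e^{-\ell}$. The bound for $D$ follows by stochastic ordering.

(b) We have $-b(\sigma)I_\pm=(z+k)M(\mp z)$, and likewise for $j_*$ at the level $z_*$. If $b(\sigma)\le0$, then
$$(z+k)M(-z)\ge(z_*+k_\mu(z_*))M(-z_*).$$
If $b(\sigma)>0$, then $z\le z_*<0$ and the same holds with $M(\cdot)$ in place of $M(-\,\cdot)$.

The derivative of $zM(-z)$ is $M''(-z)\ge c(1+|z|)^{-3}$. On $[-T,0]$ the derivative of $zM(z)$ is at least $c$. By Lemma \ref{model} and \eqref{H}, replacing the factor $z$ by $z+k_\mu(z)$ changes these derivatives by at most one half. Since $z_*-z\ge c\bar\ell/(1+|z|)$ and $M(-z)\le C/(1+|z|)$, the claim follows for $\ell\le1$. For $\ell>1$, use $k_\mu(z_*)\ge0$ to get $k\ge c(1+|z|)^{-3}$, and note that $k_\mu(z)\le C/\sqrt m$.

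(c) The event $\{X_\mu\le-T-2\}$ has probability at least $c$, and on it $\tau\le-c\rho(1+|z|)$. Now apply \eqref{cubic}.
\end{proof}

The derivative bounds in (b) also show that $p_\circ$ increases with $z$ in the range \eqref{H}.

\begin{lemma}\label{avg}
Let $c_1,C_1,A_0>0$, and let the constants here and in \eqref{H} also depend on them. Suppose that each ray of Lemma \ref{dec} is given a number
\begin{equation}\label{ktilde}
\tilde k\ge k_\mu(z)+c_1\bar\ell\,(1+|z|)^{-3}-C_1(\mu-\mu_\circ)^2/m.
\end{equation}
Then for every $A\ge A_0$,
$$\E\frac1{A+\tilde k}\le\frac1{A+k_\circ}-\frac{c\,\E D}{\sqrt m\,(A+k_\circ)^2}.$$
\end{lemma}

\begin{proof}
We may assume equality in \eqref{ktilde}. Put
$$U(k)=\frac{3\sqrt m}2(A+k_\circ)^2\Big(\frac1{A+k_\circ}-\frac1{A+k}\Big).$$
It suffices to find $\varepsilon>0$ and a constant $\nu\in[1,2]$ such that on every ray
\begin{equation}\label{lag}
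U(\tilde k)+\nu\big(B(J)-3\varepsilon D(J)\big)\ge0.
\end{equation}
Indeed, Lemma \ref{sym} then gives $\E U(\tilde k)\ge\varepsilon\,\E D$. We choose $\varepsilon$ small first, and then $m$ and $N$ large.

\step1 Treat the family $J_\mu$.

By Lemma \ref{model},
$$U_\mu:=U\big(k_\mu(z)-C_1(\mu-\mu_\circ)^2/m\big)=\mu^3-\mu_\circ^3+O(1/N)\quad\text{in }C^2[0,1).$$
As $m\to\infty$, the density of $X_\mu$ and its $\mu$-derivatives converge to those of a standard Gaussian. Hence $\Xi(J_\mu)\to(1+2\varepsilon\rho^2)^{-1/2}$ uniformly. The maximum defining $\Xi$ is nondegenerate, so the convergence holds in $C^2(\Omega)$, where $\Omega=[0.6,0.8]$. Therefore $B(J_\mu)=\mu_\circ^2-\mu^2+O(\varepsilon)$, uniformly and in $C^2(\Omega)$. Also $D(J_\mu)\to1-\mu/\rho$ in $C^2(\Omega)$.

These three functions vanish at $\mu_\circ$. Choose $\nu$ so that $U_\mu+\nu(B(J_\mu)-3\varepsilon D(J_\mu))$ is stationary at $\mu_\circ$. Then $\nu$ is close to $3\mu_\circ/2$. The polynomial
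$$\mu^3-\mu_\circ^3+\tfrac32\mu_\circ(\mu_\circ^2-\mu^2)=(\mu-\mu_\circ)^2(\mu+\mu_\circ/2)$$
has second derivative greater than $1$ on $\Omega$, and is bounded away from $0$ off $\Omega$. Consequently
$$U_\mu+\nu\big(B(J_\mu)-3\varepsilon D(J_\mu)\big)\ge0\ \text{ on }\Omega,\qquad U_\mu+\nu B(J_\mu)\ge c\ \text{ off }\Omega.$$

\step2 Pass to a general ray.

We have $U(\tilde k)\ge U_\mu+cN\bar\ell$ and $B(J)\ge B(J_\mu)-\bar\ell/\varepsilon$. Half of the gain $cN\bar\ell$ pays for the loss in $B$. Since $s\ge0$ on the ray, $D(J)\le2$, and \eqref{lag} follows for $\mu\notin\Omega$.

For $\mu\in\Omega$, we have $D(J)-D(J_\mu)\le\min\{3,d/\sqrt m\}$. If $\ell\le1$, then $\varpi\rho^3\ge cd/m$. So Lemma \ref{osc}(c) gives $N\bar\ell\ge c\min\{N,d/\sqrt m\}$, which is trivial for $\ell>1$. The constants $c$ do not depend on $\varepsilon$, so the other half of the gain pays for the loss in $D$.
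\end{proof}

\subsection{The local inequality}

For $K_0,K_1\in\Kos$, let $K_t=(1-t)K_0+tK_1$ and $g(t)=\gamma(K_t)$. By Pr\'ekopa's theorem, $g$ is log-concave.

\begin{proposition}\label{local}
There is an absolute constant $c_2>0$ such that the following holds for $n\ge n_0(T)$. Let $t_0\in(0,1)$ and $g(t_0)=a=\Phi(z)$, with $-T\le z\le c_2m^{1/6}$. If $q$ is $C^2$ near $t_0$, $q\le g$ and $q(t_0)=a$, then
\begin{equation}\label{loc}
qq''\le(1-p_\circ)q'^2\quad\text{at }t_0.
\end{equation}
The inequality is strict if $q'(t_0)\ne0$ and $K_{t_0}$ is not a centered ball.
\end{proposition}

Decompose $K=K_{t_0}$ by Lemma \ref{dec}. Let $z_1>0$ be the absolute constant of Lemma \ref{needle} below.

\begin{proof}[Proof for $z\ge z_1$]
We use Section \ref{sec:avg} with $T=0$, which determines $c_2$. On the line containing a ray, the upper endpoints $\sigma_\pm$ of $K_{t_0\pm h}$ satisfy $\sigma_++\sigma_-\le2\sigma$. Hence, for fixed $v\in\R$ and small $h>0$,
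$$(1+vh)g(t_0+h)+(1-vh)g(t_0-h)-2a\le\E S_h,$$
where
$$S_h=\sup_\tau\big[(1+vh)G(\sigma+\tau)+(1-vh)G(\sigma-\tau)-2a\big]\ge0.$$
A line missing one of the two bodies contributes a negative amount, because $a>\frac12$.

By Lemma \ref{conc}, $G(\sigma\pm\tau)\le\Phi(z\pm x)$ with $x=\tau J(\sigma)/\varphi(z)$. Since $z>0$, we have $\Phi(z+x)+\Phi(z-x)-2a\le-c_z\min\{x^2,1\}$. So $S_h=O(h^2)$ uniformly in the ray, and only $x=O(h)$ matters in the supremum. Taylor's formula gives
$$\frac{S_h}{h^2}\to\frac{v^2J(\sigma)^2}{|J'(\sigma)|}=\frac{v^2\varphi(z)}{z+k}.$$
By dominated convergence, $q''+2vq'\le v^2\Lambda$, where $\Lambda=\varphi(z)\,\E(z+k)^{-1}$. The choice $v=q'/\Lambda$ gives $q''\le-q'^2/\Lambda$.

Lemmas \ref{osc}(b) and \ref{avg}, with $A=z$, give $\Lambda\le\varphi(z)/(z+k_\circ)$. This is strict unless $K$ is a ball, by Lemma \ref{sym}. Now \eqref{loc} follows from \eqref{kp}.
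\end{proof}

\subsection{Moving the rays}

It remains to treat $-T\le z\le z_1$. Identify $\theta^\perp$ with $\R^m$ and put $\mathsf A=\operatorname{diag}(\alpha_i)$.

\begin{lemma}\label{move}
Let $L$ be a convex body. After enlarging the probability space, one can attach to each ray of $K$ a vector $v\in\R^m$, a symmetric $m\times m$ matrix $H$ and numbers $\eta_0,\eta_1$ with the following properties. The matrix $\Id+\tau\mathsf A+H$ is positive semi-definite for $s\ge s_0+\eta_0$. Moreover, for $0\le t\le1$ the functions
$$J^t(s)=J(\sigma)\,e^{(|y|^2-|y+tv|^2+\sigma^2-s^2)/2}\det(\Id+\tau\mathsf A+tH),$$
$$I(t)=\int_{s_0+t\eta_0}^{\sigma+t\eta_1}J^t\,ds,\qquad W(t)=\int_{s_0+t\eta_0}^\infty J^t\,ds$$
satisfy
$$I(1)=\gamma(L)\ \text{almost surely},\qquad\E W(1)\le1,\qquad\E I(t)\le\gamma((1-t)K+tL).$$
\end{lemma}

\begin{proof}
\step1 Treat a nondegenerate family of rays.

Replace $u$ by the signed distance to the boundary of a convex body whose support function $\psi_0$ is $C^{1,1}$. Its rays lie on the lines $\nabla\psi_0(\theta)+\R\theta$, with derivatives taken on the sphere. Let $\Sigma_0(\theta)$ be the part of the ray lying in $K$. The map $(\theta,s)\mapsto\nabla\psi_0+s\theta$ is locally Lipschitz. So the law $\vartheta$ of $\theta$ under $\gamma|_K/a$ is absolutely continuous.

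By Brenier's theorem \cite{Bre}, the gradient of a convex function $u_1$ pushes $\gamma|_L/\gamma(L)$ to $\vartheta$. Put $\psi_1(\theta)=\max_{x\in L}(\langle x,\theta\rangle-u_1(x))$, and let $\Sigma_1(\theta)$ be the set of maximizers. For $\vartheta$-almost every $\theta$, both $\psi_i$ are twice differentiable. Then $\Sigma_i(\theta)$ is a segment of $\nabla\psi_i+\R\theta$ on which $\nabla^2\psi_i+s\,\Id\ge0$.

Both families are monotone: $\langle x-x',\theta-\theta'\rangle\ge0$ for $x\in\Sigma_i(\theta)$ and $x'\in\Sigma_i(\theta')$. Hence, for each $t$, the open rays $(1-t)\Sigma_0+t\Sigma_1+(0,\infty)\theta$ are pairwise disjoint. They are parametrized with Jacobian $\det((1-t)\nabla^2\psi_0+t\nabla^2\psi_1+s\,\Id)$.

Let $s_0,\sigma$ be the endpoints of $\Sigma_0$, and let $s_0+\eta_0,\sigma+\eta_1$ be those of $\Sigma_1$. Put
$$y=\nabla\psi_0,\quad v=\nabla\psi_1-\nabla\psi_0,\quad\mathsf A=(\nabla^2\psi_0+\sigma\,\Id)^{-1},\quad H=\mathsf A^{1/2}(\nabla^2\psi_1-\nabla^2\psi_0)\mathsf A^{1/2}.$$
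Normalize $J^t$ by $I(0)=a$. The area formula gives all three assertions, with expectation under $\vartheta$. What is missing is that $W(0)$ need not equal $1$.

\step2 Approximate the rays of $u$.

Choose a sublevel set $Q$ of $u$ containing $K$ in its interior. It is bounded, since otherwise $u$ would be constant in some direction and many rays would miss $K$. Inside $Q$, the function $u$ is a constant minus the distance to $\partial Q$. Almost every ray crosses $\partial Q$, and its length inside $Q$ is the radius of the largest inscribed ball touching at the crossing point.

Let $Q_\delta$ be the image of $Q$ under $x\mapsto x/\sqrt{1+\delta|x|^2}$. Its squared gauge is $\|x\|_Q^2+\delta|x|^2$, so Step 1 applies to $Q_\delta$. The maps tend to the identity in $C^2$ as $\delta\to0$. Hence, at almost every point of $\partial Q$, the normal, the curvatures and the radius of the largest touching ball at the image point converge to those of $Q$.

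Parametrize the rays by $\partial Q\times\R$. The Gaussian densities in these coordinates converge pointwise and have mass at most $1$. Their limit has mass $1$, so they converge in $L^1$. Almost every limiting line meets the interior of $K$, so the endpoints of $\Sigma_0$ also converge. Therefore the law of $(|y|,\mathsf A,s_0,\sigma)$ tends to that of the rays of $K$, and $W(0)\to1$ in probability.

The variables $y,v,\eta_0,\eta_1$ are bounded, because $K$ and $L$ are bounded. By the positivity of the matrices, $I(\frac12)\to\infty$ as $\|H\|\to\infty$, locally uniformly in the ray. Since $\E I(\frac12)\le1$, the law of $H$ is tight. Take a weak limit of the joint laws. The identity $I(1)=\gamma(L)$ is preserved by continuity, and the two inequalities by Fatou's lemma.
\end{proof}

Assume that $h=\log(\gamma(L)/a)>0$, and put
$$\cI=(\log I)'(0),\qquad\cN=(\log W)'(0),\qquad\cL=\cI-\cN,\qquad\cG=\cI-h.$$
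The function $I$ is log-concave by Pr\'ekopa's theorem, so $\cG\ge0$. Each $J^t/W(t)$ is a needle. Its logarithmic derivative $\operatorname{tr}(\mathsf A(\Id+\tau\mathsf A+tH)^{-1})-s$ is jointly convex in $(t,s)$. By Lemma \ref{conc}, $\Phi^{-1}(I/W)$ is concave in $t$. Hence
\begin{equation}\label{L}
h-\log W(1)\le\log\Phi(z+M(z)\cL)-\log a\le\cL,\qquad\text{and so}\qquad\E\cL\ge h.
\end{equation}

\begin{lemma}\label{needle}
There is an absolute constant $z_1>0$ such that the following holds for $-T\le z\le z_1$ and $n\ge n_0(T)$. There is a number $\omega=O(1/m)$ depending only on $n$ and $z$. Each ray has a number $\tilde k$ satisfying \eqref{ktilde}, with $c_1,C_1$ depending only on $T$. With $\tilde p=1+M(z)(z+\tilde k)$ and $\kappa=p_\circ h$ small,
\begin{equation}\label{key}
(1+C'\kappa)\cG\ge\kappa\big[(1-\omega)\cL+\omega h\big]-\frac{\kappa^2}2\Big(\frac1{\tilde p}+\frac{C|y|^2}{m^2}\Big)-C'\kappa^3.
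\end{equation}
Here $C=C(T)$, while $C'$ depends on $T,n,K$ but not on the ray or on $L$.
\end{lemma}

\begin{proof}
Let $\mathsf P$ be the law with density $J$, and $\mathsf P_-$ the law with density $J/a$ on $[s_0,\sigma]$. Write $\mathsf Pf$ for the integral of $f$.

\step1 Express $\cG$ by transport.

Let $s\mapsto s+\eta(s)$ be the increasing map from $\mathsf P_-$ to the law with density $J^1/I(1)$ on $[s_0+\eta_0,\sigma+\eta_1]$. Put
$$\mathsf N=(\Id+\tau\mathsf A)^{-1/2}(H+\eta\mathsf A)(\Id+\tau\mathsf A)^{-1/2},\qquad\mathsf N_{ii}=\frac{H_{ii}+\alpha_i\eta}{1+\alpha_i\tau}.$$
Differentiating $I(t)=\int J^t(s+t\eta)(1+t\eta')\,ds$ gives
$$\cI=-\langle y,v\rangle+\mathsf P_-[\eta'-s\eta+\operatorname{tr}\mathsf N].$$
Also $\log(J^1(s+\eta)(1+\eta')/J)=h$ pointwise. Subtracting, with $\psi(x)=x-\log(1+x)$, we get
\begin{equation}\label{G}
\cG=\tfrac12|v|^2+\mathsf P_-\big[\psi(\eta')+\tfrac12\eta^2+\operatorname{tr}\psi(\mathsf N)\big].
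\end{equation}

A \emph{test} $\mathbf f=(f,f_0,(f_i),\mathbf w)$ consists of bounded functions and a vector. Put
$$\langle\mathbf f\rangle=\mathsf P_-\Big[f\eta'+f_0\eta+\sum f_i\mathsf N_{ii}\Big]+\langle\mathbf w,v\rangle,\qquad\|\mathbf f\|^2=\mathsf P_-\Big[f^2+f_0^2+\sum f_i^2\Big]+|\mathbf w|^2.$$
We have $\operatorname{tr}\psi(\mathsf N)\ge\sum\psi(\mathsf N_{ii})$, and $\psi(x)\ge tx-t^2/2-|t|^3$ for $|t|\le\frac12$. Therefore, for small $|t|$,
\begin{equation}\label{test}
\cG\ge t\langle\mathbf f\rangle-\tfrac12t^2\|\mathbf f\|^2-C'|t|^3,
\end{equation}
uniformly over uniformly bounded tests.

\step2 Choose two tests.

Let $\xi=G/J$ and $\mathbf f=(\xi',\xi,(\alpha_i\xi/(1+\alpha_i\tau)),0)$. We have $(J\xi')'=-b'G$, $\xi'(\sigma)=p$ and $(J\xi')(s_0)=J(s_0)$. Integration by parts gives
$$\langle\mathbf f\rangle=\frac{pJ(\sigma)\eta_1-J(s_0)\eta_0}a+\sum H_{ii}\Big(\mathsf P_-\frac1{1+\alpha_i\tau}-1\Big).$$
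Taking $\eta=\xi$ and $H=0$ in this identity shows that $\|\mathbf f\|^2=p$. Direct differentiation gives
\begin{align*}
\cI&=-\langle y,v\rangle+\sum H_{ii}\,\mathsf P_-\frac1{1+\alpha_i\tau}+\frac{J(\sigma)\eta_1-J(s_0)\eta_0}a,\\
\cN&=-\langle y,v\rangle+\sum H_{ii}\,\mathsf P\frac1{1+\alpha_i\tau}-J(s_0)\eta_0.
\end{align*}

For a number $w=O(1/m)$, define the signed measure $\pi=(1-p)\mathsf P_-+p(1-w)\mathsf P$. Put
$$e(\alpha)=\int\frac{d\pi}{1+\alpha\tau}-1,\quad e_i=e(\alpha_i),\quad e_0=J(s_0)\Big(\frac{1-p}a+p(1-w)\Big),\quad e_\infty=e_0+\sum_{i\ge1}\alpha_ie_i.$$
The three formulas above combine to
$$\langle\mathbf f\rangle=p(\cL+w\cN)+\cR,\qquad\cR=pw\langle y,v\rangle+\sum_{i\ge1} e_iH_{ii}-e_0\eta_0.$$
For every $\eta$ with $\eta(s_0)=\eta_0$, we have $\cR=\langle\mathbf g\rangle$, where
$$\mathbf g=\big(e_0(a-G)/J,\ -e_\infty,\ (e_i(1+\alpha_i\tau)),\ pwy\big).$$
Taking $\eta=\xi$, $H=0$ and $v=0$ shows that $\mathbf g$ is orthogonal to $\mathbf f$. So \eqref{test}, applied to $\mathbf f-\mathbf g$, gives
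\begin{equation}\label{near}
\cG\ge t(\cL+w\cN)-\frac{t^2}2\Big(\frac1p+\frac{\|\mathbf g\|^2}{p^2}\Big)-C'|t|^3,
\end{equation}
once the tests are known to be bounded. For $w=0$, integrating $b=\sum\alpha_i/(1+\alpha_i\tau)-s$ against $\pi$ gives
\begin{equation}\label{einf}
e_\infty=\int\tau\,d\pi.
\end{equation}

\step3 Bound the tests uniformly.

Let $\varsigma\le1$ be the standard deviation of $J$. Log-concavity gives $p_0\le p\le1/(1-a)$ and $0\le\xi'\le1/(1-a)$ on $[s_0,\sigma]$. By \eqref{lc}, $J(s')\le CJ(s)$ for $s_0\le s'\le s\le\sigma$. So $\xi\le C\min\{s-s_0,1\}$, and $e_0(a-G)/J$ is bounded. As $\alpha_i/(1+\alpha_i\tau)\le1/(s-s_0)$, the test $\mathbf f$ is bounded.

On $[s_0,\sigma]$ we have $-b'\ge\sum\alpha_i^2$. With \eqref{lc} and $G(\sigma)=a$, this gives the first of the bounds
\begin{equation}\label{mom}
\varsigma^2\sum\alpha_i^2\le C,\qquad\mathsf P(1+\alpha_i\tau)^{-3/2}\le C.
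\end{equation}
For the second, write $J=(1+\alpha_i\tau)\tilde J$. Then $(\log\tilde J)'\ge-C/\varsigma$ on $[s_0,\sigma]$. Where $1+\alpha_i\tau\le\frac12$, compare $\tilde J$ at $\tau$ and at $\tau+c\varsigma$. This gives $\tilde J\le C\alpha_i^{-1}\varsigma^{-2}e^{-c/(\alpha_i\varsigma)}$ there, and the bound follows by integration.

Now $e_i=-pw-\alpha_i\int\tau(1+\alpha_i\tau)^{-1}d\pi=-pw+O(\alpha_i\varsigma)$. Thus, for $w=0$, \eqref{einf} shows that $\mathbf g$ is bounded and $\|\mathbf g\|\le C$. We use $w\ne0$ only when $\sum\alpha_i^2\le C$, and then $\mathbf g$ is bounded as well.

\step4 Treat the rays with $\ell>\ell_0$, where $\ell_0>0$ is fixed in Step 5.

Take $w=0$. Apply \eqref{G} to the whole half-lines instead of the segments, and discard the part beyond $\sigma$. The test $\mathbf g$ then gives
$$\cN-\log W(1)\ge t'\cR-Ct'^2$$
for small $|t'|$. By the first inequality in \eqref{L}, $\cG-(\cN-\log W(1))$ is at least $\cL-\log\Phi(z+M(z)\cL)+\log a$. This is a convex function of $\cL$ that vanishes to first order at $0$ and has second derivative $p_0$ there. Hence
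$$\cG\ge t\cL+t'\cR-\frac{t^2}{2p_0}-Ct'^2-C'|t|^3.$$
The test $\mathbf f$ gives
$$\cG\ge t\cL+\frac tp\cR-\frac{t^2}{2p}-C'|t|^3.$$
Average these with weights $1-\delta$ and $\delta$, choosing $t'=-\delta t/((1-\delta)p)$ to cancel $\cR$. The coefficient of $-t^2/2$ is at most $(1-\delta)/p_0+\delta/p+C\delta^2$. By Lemma \ref{osc}(b), $p-p_0\ge c\ell_0$. Taking $\delta=c'\ell_0$ gives
\begin{equation}\label{far}
\cG\ge t\cL-\frac{t^2}{2(p_0+c\ell_0^2)}-C'|t|^3.
\end{equation}

\step5 Treat the rays with $\ell\le\ell_0$.

Here $o(1)$ is uniformly small when $\ell_0$ is small and $n$ is large, and $\varsigma$ is comparable with $\rho$. Take $w=\omega$ if $\mu\in\Omega=[0.6,0.8]$, and $w=0$ otherwise. The number $\omega$ is chosen below. We claim that
\begin{equation}\label{gbound}
\|\mathbf g\|^2\le(1-p_0+ap_0)^2\ell_-+o(1)\ell+\frac{C(\mu-\mu_\circ)^2}m+\frac{C|y|^2}{m^2}.
\end{equation}

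\emph{The endpoint term.} For $x<0$, one has $V_\mu''/V_\mu'^2\le5/x^2+4/m$. To check this, separate the cases $1+\mu x/\sqrt m\ge\frac12$ and $1+\mu x/\sqrt m<\frac12$. Integration by parts then shows, as $\mathbb P(X_\mu\le x)\to0$ and $m\to\infty$, that
$$e^{-2V_\mu(x)}\int_x^{x_*}e^{V_\mu}\le(1+o(1))\int_{-\infty}^xe^{-V_\mu}.$$
The normalized density $j_*$ has mass at most $(a+o(1))\ell_-$ to the left of $s_0-\sigma$. Since $j/j_*$ is nondecreasing and at most $1$ for $\tau\le0$, we obtain
$$J(s_0)^2\int_{s_0}^\sigma\frac{ds}J\le(a+o(1))\ell_-.$$
So the first component of $\mathbf g$ contributes at most $((1-p_0+ap_0)^2+o(1))\ell_-$. For $\mu\in\Omega$ the integral of $1/J$ tends to infinity, so also $e_0^2=o(1)\ell$.

\emph{The terms $e_i$.} Let $\pi_*$ and $e_*$ be defined as $\pi$ and $e$, but from $j_*$ at the level $z_*$. The total variation of $\pi-\pi_*$ is $O(\ell)$. The function $\phi=\tau/(1+\beta\tau)$ has fourth moment $O(\rho^4)$ under $|\pi|$ and $|\pi_*|$. By H\"older's inequality,
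$$\int\phi\,d(\pi-\pi_*)=O(\rho\,\ell^{3/4}).$$
For a Gaussian density and $w=0$, one has $\int\tau\,d\pi=0$. It follows that, for $w=0$, the quantity $\rho^{-1}\int\phi\,d\pi_*$ and its first derivatives in $(\mu,z_*)$ are $O(m^{-1/2})$. Hence $e_*(\beta)=-\beta\int\phi\,d\pi_*$ and its first derivatives are $O(1/m)$.

A general $w$ subtracts from $e_*(\beta)$ the product of $w$ and a smooth factor bounded above and below. Choose $\omega=O(1/m)$ so that $e_*(\beta)=0$ when $w=\omega$, $\mu=\mu_\circ$ and $z_*=z$. Then, for all $\mu$, we have $|e_*(\beta)|\le C(|\mu-\mu_\circ|+\ell)/m$, and so
$$m\,e(\beta)^2\le C\ell^{3/2}+C(\mu-\mu_\circ)^2/m.$$
Next, by \eqref{mom} and H\"older's inequality,
\begin{align*}
|e_i-e(\beta)|&=|\alpha_i-\beta|\,\Big|\int\phi\,d\pi-\alpha_i\int\frac{\tau\phi\,d\pi}{1+\alpha_i\tau}\Big|\\
&\le C|\alpha_i-\beta|\,\rho\,\big(m^{-1/2}+\ell^{3/4}+\alpha_i\rho\big).
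\end{align*}
Lemma \ref{osc}(c) gives $\varpi\rho^3\le C\ell$. Thus $\max_i\alpha_i\rho=o(1)$ and $\sum(\alpha_i-\beta)^2\alpha_i^2\rho^4=o(1)\ell$. Moreover, $\sum(\alpha_i-\beta)^2\rho^2$ is always bounded. For $\mu\in\Omega$ it is at most $2\varpi/\beta\le C\sqrt m\,\ell$. Altogether,
$$\sum_{i\ge1}e_i^2\le o(1)\ell+C(\mu-\mu_\circ)^2/m.$$

\emph{The term $e_\infty$.} For $\mu\in\Omega$, use $e_\infty^2\le2e_0^2+C\sum_{i\ge1}e_i^2$. For $\mu\notin\Omega$, \eqref{einf} and the same comparison with $\pi_*$ give $e_\infty=O(m^{-1/2}+\ell^{3/4})$. This proves \eqref{gbound}.

We now compare \eqref{gbound} with the gain in $p$. Since $p-1=-b(\sigma)I_-=(p_\mu(z_*)-1)e^{-\ell_-}$, we have
$$p=p_\mu(z)+\Theta\ell+(1-p_0)\ell_-+o(1)\ell.$$
Here $\Theta=(1-a)MM''$ is the derivative of $p_0$ with respect to the log-odds of $a$. By the log-convexity of $M$, $\Theta\ge(1-a)p_0^2$. Therefore
$$\Theta+1-p_0-(1-p_0+ap_0)^2\ge p_0\big[p_0(1-a)+(1-p_0)(1-a)^2-a^2\big].$$
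For $z\le0$ we have $p_0\le1$ and $a\le\frac12$, so the right side is positive. It remains positive up to some absolute $z_1>0$, which we now fix.

Fix $\ell_0$ small, and use $1/p+x/p^2\le1/(p-x)$ for $0\le x<p$. We obtain
\begin{equation}\label{ptilde}
\frac1p+\frac{\|\mathbf g\|^2}{p^2}\le\frac1{p_\mu(z)+c\ell-C(\mu-\mu_\circ)^2/m}+\frac{C|y|^2}{m^2}.
\end{equation}

\step6 Conclude.

If $w=\omega$, then $\cL+\omega\cN=(1-\omega)\cL+\omega h+\omega\cG$. So \eqref{near} and \eqref{ptilde}, with $t=\kappa$, give \eqref{key}.

On the other rays, use \eqref{far}, or \eqref{near} and \eqref{ptilde}, with $t=(1-\omega)\kappa$. This gives \eqref{key} up to an error $O(\kappa^2/m)$, which is absorbed by decreasing $\tilde p$ by $C/m$. This is compatible with \eqref{ktilde}. Indeed, either $|\mu-\mu_\circ|\ge c$, or we have the margin $c\ell_0^2$ while $p_\mu-p_0=O(m^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $-T\le z\le z_1$]
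The concave function $\log g$ is touched from below at $t_0$, so $g'(t_0)=q'(t_0)$. If this number is zero, then $g\le a$ and so $q''(t_0)\le0$. Otherwise, reversing $t$ if necessary, assume that it is positive.

Apply Lemma \ref{move} to $L=K_{t_0+\delta}$ with $\delta>0$ small. Then $h=\delta(\log q)'(t_0)+o(\delta)$. Since $I(t)\ge a$ and $\E I(t)\le g(t_0+t\delta)$, Fatou's lemma gives $\E\cI\le\delta(\log q)'(t_0)$. As $q\le g$, it follows that
$$\E\cG\le-\tfrac12\delta^2(\log q)''(t_0)+o(\delta^2).$$

Apply Lemma \ref{avg} with $A=z+1/M(z)>0$, so that $\tilde p=M(z)(A+\tilde k)$. Together with Lemma \ref{sym}, it gives
$$\Lambda:=\E\Big(\frac1{\tilde p}+\frac{C|y|^2}{m^2}\Big)\le\frac1{p_\circ}-\Big(\frac c{\sqrt m}-\frac Cm\Big)\E D\le\frac1{p_\circ}.$$
The last inequality is strict unless $K$ is a ball. Averaging \eqref{key} and using \eqref{L}, we get
$$\E\cG\ge\tfrac12p_\circ(2-p_\circ\Lambda)h^2-O(h^3).$$
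Letting $\delta\to0$ yields $-(\log q)''\ge p_\circ(2-p_\circ\Lambda)((\log q)')^2$ at $t_0$. This implies \eqref{loc} and the assertion about strictness.
\end{proof}

\subsection{From the local inequality to the theorems}

Choose $T$ with $\Phi(-T)\le a_0$. Choose $c_0$ so that $a\le1-e^{-c_0n^{1/3}}$ implies $z+1\le c_2m^{1/6}$ for large $n$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0=K$, $K_1=L$ and
$$f(t)=R(K_t)-(1-t)R(K_0)-tR(K_1).$$
Suppose that $f$ is negative somewhere. For small $\delta>0$, the function $f(t)+\delta t(1-t)$ has a negative minimum at some $t_0\in(0,1)$. Then $g(t_0)$ lies between $g(0)$ and $g(1)$, so Proposition \ref{local} applies there.

Moreover, $R(K_t)$ is touched from below at $t_0$ by a function $r(t)$ with $r''=2\delta$. The function $q(t)=\gamma(r(t)B^n)$ satisfies
$$qq''-(1-p_\circ)q'^2=qJ_\circ(r)\,r''>0\quad\text{at }t_0.$$
This contradicts \eqref{loc}, and \eqref{sharp} follows.

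Suppose that $f$ vanishes at an interior point. If $\gamma(K)=\gamma(L)$, equality holds in the Pr\'ekopa-Leindler inequality. By Dubuc's theorem \cite{Dub}, $K$ and $L$ are translates, and hence equal.

Let $\gamma(K)\ne\gamma(L)$. Near an interior zero of $f$, the measures $g(t)$ are in the permitted interval. Applying \eqref{sharp} between a nearby $K_t$ and the endpoint on the other side of the zero shows that $f(t)=0$. Thus the interior zeros form an open and closed set, and $f\equiv0$. The strict case of Proposition \ref{local}, with $q=g$, shows that every $K_t$ with $0<t<1$ is a centered ball. So are $K$ and $L$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Put $\alpha=p_\circ(z)$. If $K_0,K_1$ have measure at least $a$, then $g(t_0)=\Phi(z')$ with $z'\ge z$ for every $t_0$. We claim that every $q$ touching $g$ from below at $t_0$ satisfies $qq''\le(1-\alpha)q'^2$ there.

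For $z'\le z+1$, this follows from Proposition \ref{local} and the monotonicity of $p_\circ$. For $z'>z+1$, Ehrhard's inequality gives it with $p_0(z')$ in place of $\alpha$, and
$$p_0(z')\ge p_0(z)+M''(z)\ge p_0(z)+M(z)k_\circ=\alpha.$$

The touching argument used above now gives \eqref{BM}. Balls of radii $R$ and $R+\delta$, with $\delta\to0^+$, exclude every larger exponent.
\end{proof}

\section{\bf Asymptotics and sharpness}

\subsection{The exponent as \texorpdfstring{$n\to+\infty$}{n tends to infinity}}

For fixed $a=\Phi(z)$, Theorem \ref{exponent} and Lemma \ref{model} give
$$\alpha(n,a)=1+\frac{az}{\varphi(z)}+\frac a{3\sqrt{2n}\,\varphi(z)}+O(n^{-1}).$$
The first two terms form the exponent supplied by Ehrhard's inequality. The third is the leading gain due to symmetry. For instance,
$$\alpha(n,\tfrac12)=1+\frac{\sqrt\pi}{6\sqrt n}+O(n^{-1}).$$

\subsection{The range of measures}

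\begin{proposition}\label{strip}
If $c>(3\log2)^{2/3}$ and $n$ is large, then \eqref{sharp} fails for some $K,L\in\Kos$ with measures in $[\frac12,1-e^{-cn^{1/3}}]$.
\end{proposition}

\begin{proof}
Consider the strip $\{|x_1|\le w\}$, where $w=tn^{1/6}$ and $t>0$ is fixed. Its Gaussian radius is $\sqrt m+x/\sqrt2$, where $\mathbb P(X_{\mu_\circ}>x)=2(1-\Phi(w))$. With $\zeta=(8m)^{-1/2}$, the left side equals $(1+o(1))e^{\zeta x^3/3}\varphi(x)/x$. Therefore
$$n^{1/6}(x-w)\longrightarrow\frac{t^2}{6\sqrt2}-\frac{\log2}t.$$
The limit is strictly convex for $t^3>6\sqrt2\log2$, that is, for $t^2/2>(3\log2)^{2/3}$. The strip has measure $1-\exp(-(t^2/2+o(1))n^{1/3})$.

Choose two values of $t$ with $(3\log2)^{2/3}<t^2/2<c$. For large $n$, the corresponding strips violate \eqref{sharp} with $\lambda=\frac12$. So do their intersections with a large ball.
\end{proof}

\section{\bf Concluding remarks}

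Theorem \ref{main} does not settle Livshyts's conjecture in full. It does not cover small dimensions, measures tending to $0$ as $n\to\infty$, or measures above $1-e^{-c_0n^{1/3}}$. In the last range, Proposition \ref{strip} shows that balls cease to be extremal. The computation there suggests that strips replace them at measure
$$1-\exp\big(-((3\log2)^{2/3}+o(1))\,n^{1/3}\big),$$
but we have not proved this.

Lemmas \ref{dec} and \ref{move} hold in every dimension and at every measure. The restrictions in our theorems come only from the averaging estimates and the analysis of single needles.

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, Birkh\"auser, 2005.
\bibitem{BBP} J. Backhoff-Veraguas, M. Beiglb\"ock, G. Pammer, Existence, duality, and cyclical monotonicity for weak transport costs, \emph{Calc. Var. Partial Differential Equations} 58 (2019).
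\bibitem{Bor} C. Borell, The Ehrhard inequality, \emph{C. R. Math. Acad. Sci. Paris} 337 (2003).
\bibitem{Bre} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{CaFM} L. Caffarelli, M. Feldman, R. McCann, Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs, \emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi, B. Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems, \emph{J. Funct. Anal.} 214 (2004).
\bibitem{CR} D. Cordero-Erausquin, L. Rotem, Improved log-concavity for rotationally invariant measures of symmetric convex sets, \emph{Ann. Probab.} 51 (2023).
\bibitem{Dub} S. Dubuc, Crit\`eres de convexit\'e et in\'egalit\'es int\'egrales, \emph{Ann. Inst. Fourier} 27 (1977).
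\bibitem{Ehr} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).
\bibitem{EM} A. Eskenazis, G. Moschidis, The dimensional Brunn-Minkowski inequality in Gauss space, \emph{J. Funct. Anal.} 280 (2021).
\bibitem{GZ} R. Gardner, A. Zvavitch, Gaussian Brunn-Minkowski inequalities, \emph{Trans. Amer. Math. Soc.} 362 (2010).
\bibitem{GJ} N. Gozlan, N. Juillet, On a mixture of Brenier and Strassen theorems, \emph{Proc. Lond. Math. Soc.} 120 (2020).
\bibitem{GRST} N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, Kantorovich duality for general transport costs and applications, \emph{J. Funct. Anal.} 273 (2017).
\bibitem{Iva} P. Ivanisvili, Boundary value problem and the Ehrhard inequality, arXiv:1605.04840.
\bibitem{Kla} B. Klartag, Needle decompositions in Riemannian geometry, \emph{Mem. Amer. Math. Soc.} 249 (2017).
\bibitem{KL} A. Kolesnikov, G. Livshyts, On the Gardner-Zvavitch conjecture: symmetry in inequalities of Brunn-Minkowski type, \emph{Adv. Math.} 384 (2021).
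\bibitem{Liv} G. Livshyts, On a conjectural symmetric version of Ehrhard's inequality, arXiv:2103.11433.
\bibitem{LMNZ} G. Livshyts, A. Marsiglietti, P. Nayar, A. Zvavitch, On the Brunn-Minkowski inequality for general measures with applications to new isoperimetric-type inequalities, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{LS} L. Lov\'asz, M. Simonovits, Random walks in a convex body and an improved volume algorithm, \emph{Random Structures Algorithms} 4 (1993).
\bibitem{NT} P. Nayar, T. Tkocz, A note on a Brunn-Minkowski inequality for the Gaussian measure, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{OAI} OpenAI, The logarithmic Brunn-Minkowski conjecture, preprint, 2026.
\bibitem{SvH} Y. Shenfeld, R. van Handel, The equality cases of the Ehrhard-Borell inequality, \emph{Adv. Math.} 331 (2018).
\bibitem{XY} G. Xiong, K.-W. Yang, The Brunn-Minkowski inequality for the generalized Gaussian distribution, arXiv:2605.24472.
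\bibitem{Yang} K.-W. Yang, The Brunn-Minkowski inequality for the Gaussian measure, arXiv:2608.05390.
\end{thebibliography}

\end{document}
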